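\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[Integral fundamental classes for oriented orbifolds]{Integral fundamental classes for oriented orbifolds and chromatic localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Zh}{\mathbb{Z}[\tfrac12]}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}'}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Mk}{MO\langle k\rangle}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\mov}{\mathrm{mov}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator*{\colim}{colim}

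\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
Cheng's Poincar\'e duality theorem gives a closed oriented orbifold a fundamental class in Morava $K$-theory at every odd prime and every height. We assemble these classes into a single virtual fundamental class in oriented bordism with $2$ inverted, defined for all compact oriented derived orbifolds. No complex structure is needed. It follows that every closed oriented orbifold receives a map of degree one from a manifold, so Steenrod's problem has the same answer for orbifolds as for manifolds. At the prime $2$ the opposite happens. For oriented, spin, string and all more highly connected structures, the passage from manifolds to derived orbifolds factors through a finite chromatic localization.
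\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

\subsection{Integral fundamental classes}
A closed oriented manifold has a class in oriented bordism. By transversality, so does the zero set of a section of an oriented vector bundle over it. Neither statement extends in an obvious way to orbifolds, since an orbifold has singular points and an orbifold bundle may have no transverse section. The usual remedy is to weight points by their isotropy groups, and this forces rational coefficients.

Morava $K$-theory offers another remedy. Extending work of Greenlees and Sadofsky on finite groups \cite{GS}, Cheng \cite{Cheng} proved that the classifying space $\Ho(U)$ of a closed oriented quotient orbifold satisfies
\[
K(n)_*(\Ho(U))\cong K(n)^{\dim U-*}(\Ho(U))
\]
at every odd prime. This gives $U$ a fundamental class and an integration map in $K(n)$. Abouzaid--Blumberg \cite{ABl} and Abouzaid--McLean--Smith \cite{AMS1,AMS2} developed these into virtual fundamental classes for moduli spaces of holomorphic curves. Such classes see one prime and one height at a time.

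Integral classes have so far required complex structures on the normal bundles of the isotropy strata. Under that hypothesis Bai and Xu \cite{BX}, following Fukaya and Ono \cite{FO}, constructed classes in integral homology, and Abouzaid and Bai \cite{AB} constructed classes in bordism. They use equivariant complex polynomials and, in the second case, resolution of complex varieties. In this paper we find the optimal coefficients under Cheng's hypothesis, which is only an orientation.

We use the language of \cite{Pardon2}. A \emph{chart} $X=(U,E,s)$ consists of a smooth orbifold $U$, not necessarily effective, a real vector bundle $E\to U$, and a continuous section $s$ with compact zero set. Its dimension is $\dim U-\operatorname{rank}E$. For $k\geq2$, a \emph{$\la k\ra$-structure} on $X$ is a lift of the map $\Ho(U)\to BO$ classifying $TU-E$ to the $(k-1)$-connected cover $BO\la k\ra$. For $k=2,4,8$ these are orientations, spin structures and string structures.

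Let $Y$ be a finite complex. The \emph{derived orbifold bordism group} $D^k_d(Y)$ is generated by the isomorphism classes of $d$-dimensional charts with a $\la k\ra$-structure and a map $U\to Y$. The relations are the following. Disjoint union is addition. We may \emph{restrict} to a neighbourhood of the zero set. We may \emph{stabilize} by a vector bundle $F$, replacing $X$ by $(F,E\oplus F,s\oplus\mathrm{id})$. The boundary of a chart with boundary is zero. Manifolds give a map $\Mk_*(Y)\to D^k_*(Y)$. We write $D_*=D^2_*$ for the oriented theory.

\begin{theorem}\label{main}
Let $Y$ be a finite complex.
\begin{enumerate}[(a)]
\item Multiplication by $2$ is invertible on $D_*(Y)$.
\item There is a homomorphism, natural in $Y$,
\[
I:D_*(Y)\longrightarrow MSO_*(Y)[\tfrac12]
\]
which sends every closed oriented manifold over $Y$ to its bordism class. It commutes with external multiplication by classes of oriented manifolds.
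\end{enumerate}
Thus $MSO_*(Y)[\frac12]$ is a natural direct summand of $D_*(Y)$, and the kernel of $MSO_*(Y)\to D_*(Y)$ is exactly the $2$-power torsion.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item For a finite group $G$, the theorem splits the transfer $M\mapsto G\times M$ from oriented bordism to $G$-equivariant oriented bordism after inverting $2$. The complex case is in \cite{AB}, where it is pointed out that the integral oriented statement fails by a theorem of Rosenzweig \cite{Ros}.
\item The map $I$ is not canonical (example \ref{ex:three}), and its construction uses an ultrafilter. We do not claim that it is multiplicative.
\end{enumerate}
\end{remark}

\subsection{Steenrod's problem for orbifolds}
Thom \cite{Thom} found integral homology classes which are not images of fundamental classes of smooth manifolds. The underlying space $|U|$ of a closed oriented orbifold has an integral fundamental class, so one can ask whether orbifolds represent more classes. They do not.

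\begin{theorem}\label{steenrod}
Let $U$ be a closed effective oriented orbifold.
\begin{enumerate}[(a)]
\item For every neighbourhood $\Omega$ of the singular set there are an integer $j\geq0$, a closed oriented manifold $M$ and a map $M\to|U|$ which, over the complement of $\Omega$, is a trivial orientation preserving covering with $2^j$ sheets.
\item There is a map from a closed oriented manifold $M$ to $|U|$ which carries $[M]$ to the fundamental class of $|U|$.
\end{enumerate}
In particular, an integral homology class of a space is represented by a closed oriented orbifold if and only if it is represented by a closed oriented manifold.
\end{theorem}

\subsection{The prime 2}
One might hope to avoid inverting $2$ by imposing a stronger structure than an orientation. Our last theorem shows that no $\la k\ra$-structure suffices, and that chromatic localization is then unavoidable. At the prime $2$, let $h=h(k)$ be the largest integer $n$ with $K(n)_*\Mk\neq0$. It is finite, and it equals $0,1,2$ for oriented, spin and string bordism (lemma \ref{height}). Let $L_h^f$ be the finite localization to heights at most $h$.

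\begin{theorem}\label{two}
For every $k\geq2$ the map from manifold bordism to derived orbifold bordism factors, naturally in $Y$, as
\[
\Mk_*(Y)\longrightarrow (L_h^f\Mk)_*(Y)\longrightarrow D^k_*(Y)\otimes\Z_{(2)}.
\]
\end{theorem}

In the other direction, Cheng's duality extends each $K(n)$-localization of $\Mk_*(Y)$ over $D^k_*(Y)$. Combining these results gives two sharp statements.

\begin{corollary}\label{sharp}
\begin{enumerate}[(a)]
\item Let $k\geq2$ and let $R$ be a commutative ring. The fundamental class map $\Mk_*(Y)\to H_*(Y;R)$ extends naturally over $D^k_*(Y)$ if and only if $2$ is invertible in $R$.
\item A closed spin manifold is null-bordant as a spin derived orbifold if and only if all its $KO$-characteristic numbers vanish.
\end{enumerate}
\end{corollary}

Section 2 recalls the $K(n)$-local virtual class and the homotopy theory we need. In section 3 we let $n$ tend to infinity and obtain a $p$-adic class for each odd $p$. These classes do not agree rationally. Section 4 corrects them, one isotropy group at a time, and proves theorems \ref{main} and \ref{steenrod}. Section 5 treats the prime $2$, and section 6 contains examples.

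The use of all heights at once goes back to Hovey's splitting of $BP^\wedge_p$ from the product of its $K(n)$-localizations \cite{Hovey95}, which was applied to virtual classes in \cite{AMS1}. Section 3.1 is a variant of that idea. Ultraproducts, taken over primes, entered chromatic homotopy theory in \cite{BSS}. The surgery on strata in section 4 is the method of Conner and Floyd \cite{CF}, used by Druschel \cite{Dr} to compute the rational bordism ring of oriented orbifolds.

\section{Recollection on virtual classes and stable homotopy theory}

We always restrict a chart to a relatively compact neighbourhood of its zero set. By Pardon's theorem \cite{Pardon1} we can then write $U=[M/\Gamma]$, where $\Gamma$ is a compact Lie group acting with finite stabilizers. Thus $\Ho(U)=M_{h\Gamma}$ and $TU=TM-\mathfrak g$, where $\mathfrak g$ is the adjoint representation. Cheng's duality takes the following form.

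\begin{theorem}[\cite{Cheng,AMS1}]\label{norm}
Let $P$ be the Thom spectrum of a virtual $\Gamma$-bundle over a compact $\Gamma$-manifold, possibly with boundary, whose stabilizers are finite. For every prime and every $n\geq0$, the norm map induces an equivalence
\[
L_{K(n)}(S^{\mathfrak g}\wedge P)_{h\Gamma}\xrightarrow{\ \simeq\ }(L_{K(n)}P)^{h\Gamma}.
\]
\end{theorem}

By induction on cells this reduces to $K(n)$-local Tate vanishing for finite groups \cite{GS,HSa}.

Let $X=(U,E,s)$ be a $d$-dimensional chart with a $\la k\ra$-structure and a map $f:U\to Y$. Choose a compact invariant submanifold $M_0\subset M$ of codimension zero containing the zeros of $s$ in its interior. The Pontryagin--Thom collapse, followed by $s$, is an equivariant map
\[
t_X:\Sph\to (M_0/\partial M_0)^{-TM}\to M_0^{E-TM}.
\]
Inverting the norm turns $t_X$ into an element of $\pi_0L_{K(n)}\Ho(U)^{E-TU}$. Apply the Thom isomorphism, cap with a class $\alpha\in\Mk^j(\Ho(U))$ and push forward by $f$. The result is
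\[
I_n(X;\alpha)\in\pi_{d-j}L_{K(n)}(\Mk\wedge Y_+).
\]

\begin{proposition}[compare \cite{Cheng,AMS1,AMS2}]\label{vfc}
The class $I_n(X;\alpha)$ does not depend on the presentation of $U$, and it has the following properties.
\begin{enumerate}[(i)]
\item It is additive in $X$, natural in $Y$, and unchanged by restriction and stabilization. It vanishes on the boundary of a chart over which $\alpha$ and $f$ extend.
\item It commutes with external multiplication by closed $\la k\ra$-manifolds.
\item If $U$ is a manifold, it is the localization of the usual class $f_*(\alpha\cap[X])$, where $[X]$ is the class of a transverse zero set.
\end{enumerate}
\end{proposition}

\begin{proof}
For a fixed presentation, (i) and (ii) follow from the same properties of $t_X$ and naturality of the norm. Taking $\Gamma$ trivial gives (iii).

Independence of the presentation goes as in \cite[Proposition 1.3]{Cheng}. Two presentations are dominated by a third, $[M'/(\Gamma\times\Gamma')]$, in which $M'\to M$ is a principal $\Gamma'$-bundle. The norm for $\Gamma\times\Gamma'$ is the norm for $\Gamma$ followed by that for $\Gamma'$. As $\Gamma'$ acts freely, the latter is adjoint to the bundle transfer $M_0^{E-TM}\to (M_0')^{E-TM'}$. This transfer is itself a Pontryagin--Thom collapse \cite{LMS}, so it carries the class $t_X$ for $M$ to the class $t_X$ for $M'$.
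\end{proof}

We need two further results. In the second, $K(\infty)=H\F_p$.

\begin{theorem}[{\cite[Appendix A]{GM}}]\label{rational}
For a finite group $G$ and a finite pointed $G$-complex $T$, passage to fixed points $\{T,S^0\}^G\otimes\Q\to\{T^G,S^0\}\otimes\Q$ is surjective.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3]{HSm}}]\label{nilp}
If a map from $\Sph$ to a $p$-local spectrum is zero on $K(n)$-homology for all $0\leq n\leq\infty$, then some smash power of it is null.
\end{theorem}

Finally, a $p$-local spectrum is $L_h^f$-local if and only if its smash product with a finite spectrum of type $h+1$ is zero. The functor $L_h^f$ is smashing and annihilates $H\F_p$ \cite{Miller}.

\section{Large heights and the $p$-adic classes}

In this section and the next, all charts are oriented.

\subsection{Letting the height tend to infinity}
Fix a nonprincipal ultrafilter $\cU$ on the positive integers. Ultraproducts of graded groups are formed degreewise.

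\begin{lemma}\label{limit}
For an odd prime $p$ and a finite complex $Y$ there is a natural homomorphism
\[
\rho:\prod\nolimits_{\cU}\pi_*L_{K(n)}(MSO\wedge Y_+)\longrightarrow MSO_*(Y)\otimes\Z_p.
\]
It commutes with external multiplication by oriented bordism classes, and sends the sequence of localizations of $y\in MSO_*(Y)$ to $y\otimes1$.
\end{lemma}

\begin{proof}
The ring $\Lambda=MSO_*\otimes\Z_{(p)}$ is polynomial over $BP_*$. Choose polynomial generators of $\Lambda$ which include $v_1,v_2,\dots$. The ring $\Lambda_n=\pi_*L_{K(n)}MSO$ is the completion of $\Lambda[v_n^{-1}]$ at $(p,v_1,\dots,v_{n-1})$; see \cite{Hovey95}.

Let $\Lambda^{(j)}$ be the quotient of $\Lambda$ by $p^j$ and all elements of degree greater than $j$. It is a finite ring. If $|v_n|>j$, there is a graded ring map $\Lambda_n\to\Lambda^{(j)}[v_n^{\pm1}]$ which sends $v_n$ to $v_n$ and every other generator to its image in $\Lambda^{(j)}$. It is defined on the completion because $p,v_1,\dots,v_{n-1}$ have nilpotent images.

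In any fixed degree, $\Lambda^{(j)}[v_n^{\pm1}]$ equals the finite group $\Lambda^{(j)}$ once $n$ is large. So we obtain ring maps $\prod_\cU\Lambda_n\to\Lambda^{(j)}$, compatible in $j$. They are $\Lambda$-linear, because a given element of $\Lambda$ involves $v_n$ for only finitely many $n$. Their limit is a $\Lambda$-algebra map $\rho_0:\prod_\cU\Lambda_n\to MSO_*\otimes\Z_p$.

Both $\Lambda$ and $\Lambda_n$ are Landweber exact \cite{Land}, and $Y$ is finite. Hence
\[
\pi_*L_{K(n)}(MSO\wedge Y_+)=\Lambda_n\otimes_\Lambda MSO_*(Y)_{(p)}.
\]
The module $MSO_*(Y)_{(p)}$ is finitely presented, so tensoring with it commutes with ultraproducts. Take $\rho=\rho_0\otimes1$.
\end{proof}

Put $\Zhat=\prod_{p\text{ odd}}\Z_p$. Applying $\rho$ to the sequence $(I_n(X;\alpha))_n$ at every odd prime defines
\[
\widehat I(X;\alpha)\in MSO_{d-|\alpha|}(Y)\otimes\Zhat .
\]
It inherits properties (i)--(iii) of proposition \ref{vfc}. The quotient $\Zhat/\Zh$ is a rational vector space, so there is an exact sequence
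\begin{equation}\label{adelic}
0\to MSO_*(Y)[\tfrac12]\to MSO_*(Y)\otimes\Zhat\to MSO_*(Y)\otimes(\Zhat/\Zh)\to0.
\end{equation}
The class $\widehat I(X;1)$ need not lie in the subgroup on the left. We now construct the terms which will correct it.

\subsection{Classes of fixed loci}
Choose one group $G$ from each isomorphism class of nontrivial finite groups of odd order. No nontrivial irreducible complex representation of $G$ is self-conjugate. Choose a set $\Phi_G$ containing one member of each conjugate pair. Over a base with trivial action, every real $G$-bundle $V$ without fixed vectors is then canonically
\begin{equation}\label{isotypic}
V=\bigoplus_{P\in\Phi_G}P\otimes_\C V_P
\end{equation}
for complex bundles $V_P$. In particular $V$ is oriented. For any $G$-bundle $E$ we write $E=E^\fix\oplus E^\mov$ for the splitting into the fixed part and its complement.

Let $X=(U,E,s)$ be a chart with $U=[M/\Gamma]$. Let $\varphi$ run over the conjugacy classes of injections $G\to\Gamma$, and let $\Gamma_\varphi$ be the centralizer of $\varphi$. The orbifold
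\[
\widetilde U^G=\coprod_\varphi\,[M^{\varphi(G)}/\Gamma_\varphi]
\]
parametrizes points of $U$ together with an embedding of $G$ in their isotropy group. It is therefore independent of the presentation. The pullbacks of $TU$ and $E$ to $\widetilde U^G$ carry fibrewise $G$-actions, and the fixed part of $TU$ is $T\widetilde U^G$. By (\ref{isotypic}), the difference $TU^\mov-E^\mov$ gives virtual complex bundles $\xi_P$ for $P\in\Phi_G$.

The centre $C$ of $G$ maps into each $\Gamma_\varphi$, and acts trivially on $M^{\varphi(G)}$ and on $E^\fix$. Dividing it out gives a chart
\[
X^G=(U^G,E^\fix,s),\qquad U^G=\coprod_\varphi\,[M^{\varphi(G)}/(\Gamma_\varphi/\varphi(C))].
\]
It is oriented, since $TU-E$ and the moving parts are oriented. The group $C$ acts on $\xi_P$ through a single character. Hence it acts trivially on the Adams operation
\[
\eta_P=\psi^{|G|}\xi_P,
\]
and $\eta_P$ descends to a virtual complex bundle on $U^G$.

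A \emph{label} $m$ for $G$ assigns an integer $r_P$ and a partition $\lambda_P$ to each $P\in\Phi_G$. Let $c_m$ be the class which is zero except on the components where every $\xi_P$ has virtual rank $r_P$, and which there equals
\[
\prod_{P\in\Phi_G}\prod_{i\in\lambda_P}c_i(\eta_P).
\]
Here the $c_i$ are the Conner--Floyd Chern classes, mapped to $MSO$. Define
\[
J_{G,m}(X)=\widehat I(X^G;c_m)\in MSO_*(Y)\otimes\Zhat .
\]
It has degree $\dim X-d(m)$, where $d(m)=2\sum_P(r_P\dim_\C P+|\lambda_P|)$.

Let $F_N(Y)\subset D_*(Y)$ be the subgroup generated by charts whose isotropy groups have order at most $N$. These subgroups exhaust $D_*(Y)$.

\begin{lemma}\label{J}
Each $J_{G,m}$ is a natural homomorphism on $D_*(Y)$ which commutes with external multiplication by oriented manifolds. A given chart has $J_{G,m}(X)\neq0$ for only finitely many $(G,m)$. If $|G|=N$, then $J_{G,m}$ vanishes on $F_{N-1}(Y)$ and maps $F_N(Y)$ into $MSO_*(Y)[\frac12]$.
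\end{lemma}

\begin{proof}
The construction of $X^G$ commutes with restriction, boundaries and products with manifolds. Stabilizing $X$ by $F$ stabilizes $X^G$ by $F^\fix$ and does not change the classes $\xi_P$. This gives the first claim.

Only finitely many groups and virtual ranks occur in a chart. If the partitions are large, then $J_{G,m}(X)$ has negative degree and so vanishes. This gives the second claim.

Finally, $U^G$ is empty if all isotropy groups have order less than $N$. It is a manifold if they have order at most $N$, and then property (iii) applies.
\end{proof}

\section{Proof of the main theorem}

We will show that the $J_{G,m}$ detect $F_N/F_{N-1}$ rationally. Groups of even order turn out to contribute nothing.

\subsection{The top stratum}
Fix $N\geq2$, and let $X=(U,E,s)$ have isotropy groups of order at most $N$. The points with isotropy of order exactly $N$ form a closed suborbifold $U_N$, which is a gerbe over a manifold. On $U_N$ the section takes values in $E^\fix$. After a compactly supported homotopy it is smooth there and transverse to zero in $E^\fix$. Its zero set in $U_N$ is a gerbe $\cG$ over a closed manifold $Z$. Let $V$ be the normal bundle of $U_N$, restricted to $\cG$.

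A \emph{stratum} will mean any collection of data of this kind. It consists of a closed manifold $Z$ over $Y$, a gerbe $\cG\to Z$ with isotropy of order $N$, real vector bundles $V$ and $E$ on $\cG$ with $V^\fix=0$, and an orientation of $TZ+V-E^\mov$. We write it as $(\cG,V,E)$, and call the one above the \emph{top stratum} of $X$. In a bordism of strata, both $V$ and $E$ must extend as vector bundles. Stabilizing $X$ by $F$ changes its top stratum to $(\cG,V\oplus F^\mov,E\oplus F)$.

\begin{lemma}\label{surgery}
If the top stratum of $X$ bounds, then $X\in F_{N-1}(Y)$.
\end{lemma}

\begin{proof}
The normal bundle of $\cG$ in $U$ is $V\oplus E^\fix$. Choose a tubular neighbourhood in which $s(0,e)=e$. After a homotopy which does not change $s$ on $U_N$, we have $s(v,e)=e$ on the disc bundle. We may also assume that the map to $Y$ is constant on its fibres.

Let $(\cG',V',E')$ be a null-bordism. Attach the disc bundle of $V'\oplus (E')^\fix$ to $U\times[0,1]$ along the disc bundle in $U\times\{1\}$, and smooth the corners. Extend the bundle by $E'$ and the section by $(v,e)\mapsto e$. This is an oriented bordism over $Y$ with compact zero set.

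At its new end, the disc bundle in $U$ has been replaced by the sphere bundle of $V'\oplus(E')^\fix$. A zero on that sphere bundle has $v\neq0$, so its isotropy group has order less than $N$. The new end therefore has no zeros with isotropy of order $N$, and it restricts to a chart in $F_{N-1}(Y)$.
\end{proof}

Now suppose that $|G|=N$ is odd. Let $Z$ be a closed oriented manifold over $Y$, and let $\xi$ be a difference of two $G$-bundles on $Z$ without fixed vectors.

\begin{definition}
A \emph{model} for $(Z,\xi)$ of multiplicity $\mu>0$ is a chart on a quotient $[M/G]$, with an invariant map $M\to Z$ over $Y$, whose top stratum consists of $\mu$ copies of a stratum $(Z\times[pt/G],V,E)$ with $V-E^\mov=\xi$. Each copy is required to map identically to $Z$.
\end{definition}

Stabilizing a model by a $G$-bundle pulled back from $Z$ gives another model.

\begin{lemma}\label{models}
Let $V$ and $W$ be $G$-bundles on $Z$ without fixed vectors. For some representation $L$ and some $\mu>0$, the pair $(Z,V-W)$ has a model whose top stratum is $\mu$ copies of $(Z\times[pt/G],V\oplus L^\mov,W\oplus L)$.
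\end{lemma}

\begin{proof}
The Thom space $Z^V$ has fixed set $Z_+$. By theorem \ref{rational} there is a $G$-map $t:S^L\wedge Z^V\to S^L$ whose restriction to fixed points is stably homotopic to $\mu$ times the projection, for some $\mu>0$. Enlarge $L$ and apply a homotopy. We can then assume that this restriction is the projection to $S^{L^\fix}$ followed by a map which has $0$ as a regular value with $\mu$ positive preimages.

Let $M=t^{-1}(L)$, an open subset of the total space of $V\oplus L$. The required chart is $([M/G],W\oplus L,(0,t))$. Its zero set is compact because $t$ is a based map.
\end{proof}

\begin{lemma}\label{span}
Every element of $F_N(Y)$ has a nonzero multiple which is congruent modulo $F_{N-1}(Y)$ to a sum of models. If $N$ is even, this sum is empty.
\end{lemma}

\begin{proof}
Let $X$ be a chart with top stratum $(\cG,V,E)$. Choose a vector bundle $F$ on $U=[M/\Gamma]$ each of whose fibres contains all irreducible real representations of the isotropy group. A large enough representation of $\Gamma$ provides one.

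Over a component of $Z$, the frames of $V,E,F$ exhibit the isotropy group as a subgroup $G$ of a product of three orthogonal groups. Let $\mathcal N$ be its normalizer there and $\mathcal C$ its centralizer. The gerbe with its three bundles is classified by a map $Z\to B(\mathcal N/G)$. So the stratum, together with $F$, defines a class in the oriented bordism of $Y\times B(\mathcal N/G)$, twisted by the orientation character of $V-E^\mov$.

The homomorphism $\mathcal C\to\mathcal N/G$ has finite kernel and image of finite index. Hence $B\mathcal C\to B(\mathcal N/G)$ is surjective on twisted rational homology, and so on twisted rational oriented bordism. Over $B\mathcal C$ the gerbe is trivial. Therefore a nonzero multiple of the top stratum is bordant, together with $F$, to a disjoint union of strata
\[
(Z_i\times[pt/G_i],V_i,E_i)
\]
carrying bundles $F_i$ which contain every irreducible representation of $G_i$.

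Stabilize $X$, and this bordism, by $F^{\oplus j}$. For $j$ large, $F_i^{\oplus j}$ contains any prescribed constant representation as a summand.

Suppose that $N$ is even. The Frobenius--Schur formula says that $\sum_\chi\nu(\chi)\chi(1)$ is the number of solutions of $g^2=1$ in $G_i$, and this number is even. So some nontrivial $\chi$ has odd degree and $\nu(\chi)\neq0$. Quaternionic characters have even degree, so $\chi$ is afforded by a real representation $P$. For $j$ large, $E_i\oplus F_i^{\oplus j}$ has a constant summand $P$. Multiplication by $-1$ on that summand is an automorphism of the stabilized stratum which reverses its orientation. Thus twice the stratum bounds, and lemma \ref{surgery} finishes the proof.

Suppose that $N$ is odd. Apply lemma \ref{models} to $V_i$ and $W_i=E_i^\mov$, obtaining a model and a representation $L_i$. For $j$ large we can write $F_i^{\oplus j}=L_i\oplus F_i'$. Stabilize the model by $E_i^\fix\oplus F_i'$. Its top stratum is now a multiple of the $i$-th stabilized stratum. After passing to a common multiple, lemma \ref{surgery} applies to the difference of a multiple of $X$ and a sum of these models.
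\end{proof}

\begin{proposition}\label{expansion}
For each $G$ of odd order $N\geq3$ and each label $m$ there is an element $x_{G,m}\in F_N(pt)\otimes\Q$ of degree $d(m)$ with the following property. For every $N\geq2$, every $Y$ and every $X\in F_N(Y)$,
\begin{equation}\label{formula}
X\equiv\sum_{|G|=N}\sum_m J_{G,m}(X)\times x_{G,m}\pmod{F_{N-1}(Y)\otimes\Q}.
\end{equation}
The sum is empty when $N$ is even.
\end{proposition}

\begin{proof}
The even case is lemma \ref{span}. Let $|G|=N$ be odd and put $\cM_G=\prod_{P\in\Phi_G}(\Z\times BU)$. By (\ref{isotypic}), a pair $(Z,\xi)$ defines a class in $MSO_*(Y\times\cM_G)$, and every class arises in this way. We claim that there is a homomorphism
\[
\kappa:MSO_*(Y\times\cM_G)\otimes\Q\to (F_N(Y)/F_{N-1}(Y))\otimes\Q
\]
such that $\mu\,\kappa[Z,\xi]$ is the class of any model of multiplicity $\mu$.

Models exist by lemma \ref{models}. To see that $\kappa$ is well defined, let $X_i$ be finitely many models with $\sum\mu_i[Z_i,\xi_i]=0$. Stabilize each $X_i$ by a bundle from $Z_i$ so that all the bundles $E_i$ in the top strata become the same constant representation. The bundles $V_i$ then define classes in the bordism of $Y\times\coprod_r\prod_PBU(r_P)$. The space $\cM_G$ is the colimit of $\coprod_r\prod_PBU(r_P)$ under addition of constant representations. So after one more constant stabilization, the top stratum of $\coprod X_i$ bounds. Lemma \ref{surgery} gives $\sum X_i\in F_{N-1}(Y)$, which proves the claim.

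The product of a manifold with a model is a model. Hence $\kappa(y\times\zeta)=y\times\kappa(\zeta)$ for $y\in MSO_*(Y)$ and $\zeta\in MSO_*(\cM_G)$.

The formula for $c_m$ defines a class on $\cM_G$. The oriented bordism of a product of copies of $BU$ is free on the duals of the monomials in Chern classes, and $\psi^{|G|}:BU\to BU$ is a rational equivalence. So $MSO_*(\cM_G)\otimes\Q$ has a basis $\{\zeta_m\}$ over $MSO_*\otimes\Q$ dual to $\{c_m\}$. Every $w\in MSO_*(Y\times\cM_G)\otimes\Q$ is then a finite sum $\sum_m\la c_m,w\ra\times\zeta_m$, where $\la c_m,w\ra\in MSO_*(Y)\otimes\Q$ is the slant product. Let $x_{G,m}$ be a lift of $\kappa(\zeta_m)/|\Out G|$ to $F_N(pt)\otimes\Q$.

By lemmas \ref{J} and \ref{span}, it remains to check (\ref{formula}) when $X$ is a model for $(Z,\xi)$, with group $G$ and multiplicity $\mu$. The other groups of order $N$ contribute nothing. The chart $X^G$ is a disjoint union indexed by $\varphi\in\Out G$. The zero set of the part indexed by $\varphi$ is $\mu$ copies of a pair $(Z^\varphi,\xi^\varphi)$. Here $\xi^\varphi$ is $\xi$ with $G$ acting through $\varphi$, and $Z^\varphi$ is $Z$ with the orientation which (\ref{isotypic}) assigns for this action. Thus $J_{G,m}(X)=\la c_m,w\ra$, where $w=\mu\sum_\varphi[Z^\varphi,\xi^\varphi]$. Letting $G$ act through $\varphi$ also makes $X$ a model for $(Z^\varphi,\xi^\varphi)$. Therefore
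\[
|\Out G|\,X\equiv\kappa(w)=\sum_mJ_{G,m}(X)\times\kappa(\zeta_m).\qedhere
\]
\end{proof}

\subsection{Proofs of theorems \ref{main} and \ref{steenrod}}

\begin{proof}[Proof of theorem \ref{main}]
(a) Let $\sigma$ be the sign representation of $C_2$. The charts $([\sigma/C_2],\sigma,x^3+tx)$, for $t\in\R$, are oriented by identifying the tangent bundle with $\sigma$, and they are all bordant. For $t=1$ the section is homotopic to $x$ through sections vanishing only at the origin. So this chart is equivalent to $[pt/C_2]$.

For $t=-1$ the zeros are one positive free orbit and the origin, near which the section is homotopic to $-x$. The automorphism $-1$ of the bundle $\sigma$ changes $-x$ to $x$ and reverses the orientation. Hence $[pt/C_2]=[pt]-[pt/C_2]$. Multiplication by $[pt/C_2]$ is therefore inverse to multiplication by $2$.

(b) We construct natural homomorphisms $I^{(N)}:D_*(Y)\to MSO_*(Y)\otimes\Zhat$. They will commute with external multiplication by manifolds, and $I^{(N)}$ will map $F_N(Y)$ into $MSO_*(Y)[\frac12]$. Start with $I^{(1)}(X)=\widehat I(X;1)$. By property (iii), it has the required behaviour on $F_1(Y)$ and sends a manifold to its bordism class.

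Given $I^{(N-1)}$, let $\delta$ be its composite with the quotient map in (\ref{adelic}). The target of $\delta$ is rational, so $\delta$ extends to $D_*(Y)\otimes\Q$. It vanishes on $F_{N-1}(Y)\otimes\Q$. For $|G|=N$, choose lifts $t_{G,m}\in MSO_{d(m)}\otimes\Zhat$ of the elements $\delta(x_{G,m})$, and put
\[
I^{(N)}(X)=I^{(N-1)}(X)-\sum_{|G|=N}\sum_mJ_{G,m}(X)\,t_{G,m}.
\]
This sum is finite for each $X$, and zero for $X\in F_{N-1}(Y)$, by lemma \ref{J}.

If $X\in F_N(Y)$, then $J_{G,m}(X)$ lies in $MSO_*(Y)[\frac12]$, and (\ref{formula}) gives
\[
\delta(X)=\sum_{G,m}J_{G,m}(X)\,\delta(x_{G,m}).
\]
So $I^{(N)}(X)$ has zero image in the quotient, and lies in $MSO_*(Y)[\frac12]$. For each $X$ the sequence $I^{(N)}(X)$ is eventually constant. We define $I(X)$ to be its eventual value.
\end{proof}

\begin{proof}[Proof of theorem \ref{steenrod}]
(a) Choose a compact suborbifold $U_0\subset\Omega$ of codimension zero which contains the singular set in its interior. Its boundary is a manifold, and $|U_0|$ is a finite complex. The class of $\partial U_0\to|U_0|$ vanishes in $D_*(|U_0|)$. By theorem \ref{main}, some $2^j$ copies of $\partial U_0$ bound an oriented manifold over $|U_0|$. Glue this manifold to $2^j$ copies of the closure of $U\setminus U_0$.

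(b) Take $\Omega$ to contain no component of $U$. Then (a) represents $2^j$ times the fundamental class of $|U|$ by a manifold. Some odd multiple of any integral homology class is also represented by a manifold \cite[\S15]{CF}. The representable classes form a subgroup, so the fundamental class is representable.
\end{proof}

\section{Chromatic localization from the viewpoint of orbifolds}

In this section the prime is $2$. We build, from quotients by elementary abelian $2$-groups, a homology theory which maps to $D^k_*$ and is $2$-locally $L_h^f$-local.

\subsection{Some real bundles}
Let $\lambda$ be the tautological line bundle on $\RP^\infty$, with $x=w_1(\lambda)$. On $(\RP^\infty)^c$ put $\omega_c=\prod_{i=1}^c(\lambda_i-1)$. Write $s_j$ for the $j$-th power sum in the Stiefel--Whitney roots.

\begin{lemma}\label{omega}
The virtual bundle $\omega_c$ has a $\la c\ra$-structure. Moreover $\omega_3$ is spin and $\omega_4$ is string. For $n\geq c-1$ we have $s_{2^{n+1}-1}(\omega_c)\neq0$, and $\omega_c$ has a nonzero Stiefel--Whitney class of odd degree.
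\end{lemma}

\begin{proof}
Each factor lifts to $\tau_{\geq1}ko$, so the product lifts to $\tau_{\geq c}ko$. Since $\pi_3ko=0$, the bundle $\omega_3$ is spin. The map $(\tau_{\geq1}ko)^{\wedge4}\to\tau_{\geq4}ko$ is zero on $\pi_4$, because $\eta^4=0$. It therefore lifts to $\tau_{\geq5}ko=\tau_{\geq8}ko$, and $\omega_4$ is string.

We have $s_j(\omega_c)=\sum_S(\sum_{i\in S}x_i)^j$, summed over the subsets $S$ of $\{1,\dots,c\}$. Let $j=2^{n+1}-1$. The monomial
\[
x_1x_2^2\cdots x_{c-1}^{2^{c-2}}x_c^{2^{n+1}-2^{c-1}}
\]
occurs only for the full subset. Its coefficient there is odd, since the exponents have disjoint binary digits. So $s_j(\omega_c)\neq0$.

Finally, $\sum_js_jt^j=tw'(t)/w(t)$ modulo $2$, where $w(t)=\sum w_it^i$. The right side would vanish if all odd $w_i$ did.
\end{proof}

The next lemma is known (see \cite{Hovey97}); we include its short proof.

\begin{lemma}\label{height}
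The number $h(k)$ is finite, and $h(2)=0$, $h(4)=1$, $h(8)=2$.
\end{lemma}

\begin{proof}
Suppose that $\omega_c$ has a $\la k\ra$-structure and that $n\geq c-1$. The Milnor operation $Q_n$ multiplies the Thom class of $\Mk$ by $s_{2^{n+1}-1}$, which is nonzero by lemma \ref{omega}. Dually, $1\in H_0(\Mk;\F_2)$ is $Q_n$ of a homology class. So $v_n$ annihilates the unit in the connective Morava $K$-homology $k(n)_*\Mk$, and $K(n)_*\Mk=0$.

This gives finiteness and the three upper bounds. The lower bounds follow from the ring maps $MSO\to H\Q$, $MSpin\to KO$ and $MString\to tmf$ \cite{AHR}.
\end{proof}

\begin{lemma}\label{bundle}
For every $k\geq2$ there are a connected finite complex $Z$, a real vector bundle $W$ on $Z$ of rank $b$, and an integer $a\geq1$, such that $w_{b-a+1}(W)\neq0$ and $\lambda\otimes(W-\R^a)$ has a $\la k\ra$-structure on $Z\times\RP^\infty$.
\end{lemma}

\begin{proof}
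The group $[\RP^\infty,\tau_{\leq k-1}BO]$ is a finite $2$-group. So $2^q(\lambda-1)$ has a $\la k\ra$-structure for some $q$.

Choose an odd $j$ with $w_j(\omega_k)\neq0$, and an integer $l\geq1$ with $lj\equiv1\pmod{2^q}$. Let $Z$ be a product of $lk$ projective spaces of large dimension, and let $W_0$ be the external sum of $l$ copies of $\omega_k$. By the K\"unneth formula, $w_{lj}(W_0)\neq0$. Choose $b\geq lj$ so large that $W_0+b$ is represented by a vector bundle $W$, and put $a=b+1-lj$. Then
\[
\lambda\otimes(W-\R^a)=\lambda\otimes W_0+(lj-1)\lambda .
\]
The first term has a $\la k\ra$-structure because $\tau_{\geq k}ko$ is a $ko$-module. The second has one because $2^q$ divides $lj-1$.
\end{proof}

\subsection{Proof of theorem \ref{two}}
With the data of lemma \ref{bundle}, consider the genuine $C_2$-spectra
\[
T'=S^{-a\sigma}\wedge Z^{W\otimes\sigma},\qquad T=\Sigma^{a-b}T'.
\]
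Thus $T$ is the Thom spectrum of a virtual $C_2$-bundle of rank zero, whose Borel construction has a $\la k\ra$-structure. We choose this structure to be the standard one at a base point. Put $A=T^{C_2}$. Let $e:\Sph\to A$ be the inclusion of the bottom cell followed by the transfer $T\to T_{hC_2}\to T^{C_2}$.

\begin{lemma}\label{unit}
The map $e$ is zero on mod $2$ homology.
\end{lemma}

\begin{proof}
The cofibre sequence $S(a\sigma)_+\to S^0\to S^{a\sigma}$ gives an equivariant map
\[
\Sph\to\Sigma S(a\sigma)_+\wedge S^{-a\sigma}.
\]
This is the Pontryagin--Thom collapse of the sphere $S(a\sigma)$, and its composite to $\Sigma S^{-a\sigma}$ is null. Smash it with the zero section $Z_+\to Z^{W\otimes\sigma}$ and take the adjoint. We get a map
\[
\partial:\Sigma^\infty Z_+\to\Sigma(S(a\sigma)_+\wedge T')^{C_2}\to\Sigma T'_{hC_2}
\]
whose composite to $\Sigma(T')^{C_2}$ is null.

We have $a\lambda=T\RP^{a-1}\oplus\R$ on $\RP^{a-1}$. By the Adams isomorphism \cite{LMS}, the middle term is therefore the Thom spectrum of $W\otimes\lambda-T\RP^{a-1}$ over $Z\times\RP^{a-1}$. The first map is the collapse of $\RP^{a-1}$ followed by the zero section. So $\partial$ pulls the Thom class back to the slant product of
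\[
w_b(W\otimes\lambda)=\sum_iw_i(W)\,x^{b-i}
\]
with $[\RP^{a-1}]$. This is $w_{b-a+1}(W)$, which is nonzero.

The bottom mod $2$ homology group of $T'_{hC_2}$ is one-dimensional. It is thus in the image of $\partial$, and maps to zero in the homology of $(T')^{C_2}$.
\end{proof}

Define $\widetilde A=\colim_N\Mk\wedge A^{\wedge N}$, with transition maps given by smashing with $e$.

\begin{lemma}\label{PT}
The map $\Mk_*(Y)\to D^k_*(Y)$ factors naturally through $\widetilde A_*(Y)$.
\end{lemma}

\begin{proof}
Let $G=C_2^N$. The external smash power $T^{\wedge N}$ is a $G$-spectrum, and there is a canonical map
\[
\pi_d(\Mk\wedge A^{\wedge N}\wedge Y_+)\to\pi_d^G(\Mk\wedge T^{\wedge N}\wedge Y_+).
\]
An element on the right is represented by a $G$-map $g:S^L\to B^E$. Here $B$ is a finite complex over $Y$ with trivial action, $E$ is a $G$-bundle on $B$, and $L$ is a representation. The virtual bundle $L-E$ has rank $d$ and a $\la k\ra$-structure on $B\times BG$.

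Let $M=g^{-1}(E)$, an open subset of $L$. Then $([M/G],g^*E,g)$ is a chart over $Y$ with a $\la k\ra$-structure. Homotopies of $g$ give bordisms, suspensions give stabilizations, and sums give disjoint unions. So we have a natural homomorphism to $D^k_d(Y)$. For $N=0$ it is the map given by manifolds.

Smashing with $e$ corresponds to including the bottom cell of a new factor $T$ and then transferring from $G$ to $G'=G\times C_2$. The first step does not change the chart. The transfer is defined by an embedding of $G'/G$ in a representation $L'$. It replaces $[M/G]$ by
\[
[(G'\times_G(M\times L'))/G']=[(M\times L')/G],
\]
and the new chart is the stabilization of the old one by $L'$. The homomorphisms are therefore compatible as $N$ increases.
\end{proof}

\begin{proof}[Proof of theorem \ref{two}]
Localize at $2$. Let $F$ be a finite spectrum of type $h+1$, with dual $F^\vee$, and consider the ring spectrum $R=F\wedge F^\vee\wedge\Mk$. The map $1\wedge e:\Sph\to R\wedge A$ is zero on $K(n)$-homology for every $n$. For $n\leq h$ this holds because $F$ is acyclic. For $h<n<\infty$ it holds because $\Mk$ is acyclic. For $n=\infty$ it is lemma \ref{unit}.

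By theorem \ref{nilp}, some smash power of $1\wedge e$ is null. Multiplying the factors $R$ together, we see that $1\wedge e^{\wedge N}:\Sph\to R\wedge A^{\wedge N}$ is null for some $N$. Then so is the $R$-module map $R\to R\wedge A^{\wedge N}$ that it determines. Hence
\[
F\wedge F^\vee\wedge\widetilde A=\colim_N R\wedge A^{\wedge N}\simeq0.
\]
Since $F\wedge F^\vee$ has type $h+1$, the spectrum $\widetilde A_{(2)}$ is $L_h^f$-local. So $\Mk\to\widetilde A_{(2)}$ factors through $L_h^f\Mk$. Now apply lemma \ref{PT}.
\end{proof}

\begin{proof}[Proof of corollary \ref{sharp}]
(a) If $2$ is invertible in $R$, forget the structure to an orientation, apply $I$, and take the fundamental class.

Otherwise $R/2\neq0$. By \cite{Mitchell} there is a simply connected finite complex $Y$ of type greater than $h$ whose reduced homology is a nonzero finite $2$-group. The Hurewicz theorem gives a map $S^j\to Y$ which is nonzero on reduced mod $2$ homology. The reduced $L_h^f\Mk$-homology of $Y$ vanishes. By theorem \ref{two}, an odd multiple of $[S^j\to Y]$ is therefore zero in $D^k_*(Y)$. Its fundamental class is nonzero in $H_j(Y;R/2)$, so no extension exists.

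(b) The $KO$-characteristic numbers are induced by maps $MSpin\to KO$. Their composites to $KO^\wedge_2$ factor through $L_{K(1)}MSpin$, and $KO_*\to\pi_*KO^\wedge_2$ is injective. By proposition \ref{vfc}, they vanish on any manifold which is zero in $D^4_*(pt)$.

For the converse we use the theorem of Anderson, Brown and Peterson \cite{ABP}. The groups $MSpin_*$ have no odd torsion. At the prime $2$, $MSpin$ is a wedge of connective covers of $KO$ and suspensions of $H\F_2$, and the projections to the former are $KO$-characteristic classes. If the $KO$-characteristic numbers of $M$ vanish, then $[M]$ comes from the Eilenberg--Mac\,Lane summands. It is then annihilated by $2$, and it vanishes in $\pi_*L_1^fMSpin$. By theorem \ref{two} an odd multiple of $[M]$ is zero in $D^4_*(pt)$, and hence so is $[M]$.
\end{proof}

\section{Some examples}

\begin{example}\label{ex:three}
Let $X=[pt/C_3]$. At a prime $p>3$ the norm map for the trivial action of $C_3$ is multiplication by $3$. So the $p$-component of $\widehat I(X;1)$ is $\frac13$, and $\widehat I(X;1)$ does not lie in $\Zh$. The corrections of section 4 are therefore necessary.

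Let $0$ denote the label with all ranks zero and all partitions empty. The chart $X^{C_3}$ consists of two points, so $J_{C_3,0}(X)=2$. The lift $t_{C_3,0}$ may be changed by any element of $\Zh$. Thus $I([pt/C_3])$ can be any prescribed element of $\Zh$. In contrast, the proof of theorem \ref{main}(a) forces $I([pt/C_2])=\frac12$.
\end{example}

\begin{example}
One cannot always take $j=0$ in theorem \ref{steenrod}(a). Let $Z$ represent the nonzero element of $MSO_5=\Z/2$. By Rosenzweig's theorem \cite{Ros}, the free $C_2$-manifold $C_2\times Z$ bounds a manifold with an orientation preserving involution. The quotient is an oriented orbifold with boundary $Z$. Let $U$ be its double, and choose $\Omega$ disjoint from a collar of $Z$. A map as in the theorem with $j=0$ would make $Z$ the boundary of an oriented manifold.
\end{example}

\begin{example}
Finiteness of the isotropy groups is essential. The orbit space of the circle acting on the unit sphere of $\C^3\oplus\R$ is the suspension of $\mathbb{CP}^2$. It has two singular points, each with link $\mathbb{CP}^2$. No multiple of $\mathbb{CP}^2$ bounds, so the conclusion of theorem \ref{steenrod}(a) fails for this space, whatever the number of sheets.
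\end{example}

\end{document}
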